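\documentclass{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\tM}{\widetilde M}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title[One-sided slicing and systolic rigidity]{One-sided slicing and the sharp systolic inequality for scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every metric on $\mathbb{RP}^n$ with scalar curvature $R\ge n(n-1)$ has a non-contractible loop of length at most $\pi$, and that the bound is attained only by the round metric. This was known for $n\le3$. The result holds on every closed manifold with a class $w\in H^1(M;\mathbb Z_2)$ such that $w^n\ne0$. It needs no spin structure and no comparison map, and it has a Listing type scaling invariant form. As a consequence, Min-Oo's conjecture is true for fillings of the round sphere that contain no shortcuts.
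\end{abstract}

\maketitle

\section{Introduction}

A lower bound on scalar curvature does not bound diameter or volume, but it does limit the size of a manifold in the directions that carry its topology. The sharp results of this kind usually measure size by a map to a model space. Llarull's theorem \cite{Ll} and its scaling invariant version by Listing \cite{Li} concern maps to the round sphere. Gromov's scalar-mean curvature comparison \cite{Gr} concerns maps to the boundary of a convex domain.

These theorems were first proved with spinors. Ko and Yao \cite{KY} developed a capillary minimal slicing to treat convex domains in dimension $4$ without a spin structure. The singularities of minimizing hypersurfaces were dealt with by Bi--Hao--He--Shi--Zhu \cite{BHHSZ}, Brendle--Wang \cite{BW} and Bi--Zhu \cite{BZ}. Wang--Wang--Xie--Zhu \cite{WWXZ} then removed the spin assumption in all dimensions, both for distance non-increasing maps to spheres and for strictly convex domains.

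Much less is known when no comparison map is given, and one asks for a sharp bound on an intrinsic quantity. The basic example is the systole, the least length of a non-contractible loop. The recent solution of Gromov's width conjecture \cite{O1} bounds the systole of an essential manifold with $R\ge n(n-1)$ by some dimensional constant. The optimal constant for $\mathbb{RP}^2$ follows from Pu's inequality \cite{Pu} and the Gauss--Bonnet theorem. In dimension $3$ one has the following result.

\begin{thm}[Bray--Brendle--Eichmair--Neves \cite{BBEN}]\label{thm:BBEN}
A metric on $\mathbb{RP}^3$ with $R\ge6$ has systole at most $\pi$. Equality holds only for the round metric.
\end{thm}

The proof uniformizes an area-minimizing projective plane, so it is tied to dimension $3$. See Kazaras--Sweeney \cite{KS} for related work on $\mathbb S^1\times\mathbb{RP}^3$. To our knowledge, the optimal constant for $\mathbb{RP}^n$ was not known for any $n\ge4$, even when $\mathbb{RP}^n$ is spin.

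\subsection{Main results}
Throughout, $M$ is a closed connected manifold of dimension $n\ge3$, and $w\in H^1(M;\mathbb Z_2)$ satisfies $w^n\neq0$. Any closed connected manifold with a map of odd degree to $\mathbb{RP}^n$ is an example. Let $\sys_w(g)$ be the least length of a loop on which $w$ is non-zero.

\begin{thm}\label{thm:main}
If $R_g\ge n(n-1)$, then $\sys_w(g)\le\pi$. Equality holds if and only if $(M,g)$ is isometric to $\mathbb{RP}^n$ with its metric of curvature $1$.

More generally, if $R_g>0$, then
\[
\inf_{w(\gamma)\ne0}\int_\gamma\sqrt{R_g}\,ds\le\pi\sqrt{n(n-1)},
\]
with equality if and only if $(M,g)$ is a round $\mathbb{RP}^n$ of some radius.
\end{thm}

We deduce this from a comparison theorem in which the model metric is arbitrary, apart from its systole.

\begin{thm}\label{thm:comp}
Let $g_0$ be a metric on $M$ with $\sys_w(g_0)\ge\pi$. Then every metric $g$ on $M$ satisfies
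\[
\lambda_1\big(-4\Delta_g+R_g-(n-1)\tr_gg_0\big)\le0 .
\]
\end{thm}

Brendle--Marques--Neves \cite{BMN} disproved Min-Oo's conjecture on the rigidity of the hemisphere. The next result shows that every counterexample shortens the distance between some pair of boundary points.

\begin{cor}\label{cor:minoo}
Let $(X^n,g)$, $n\ge3$, be compact and connected with $R_g\ge n(n-1)$. Suppose that $\partial X$ is isometric to the unit sphere $\mathbb S^{n-1}$ and has mean curvature $H\ge0$. If $d_X(x,y)=d_{\partial X}(x,y)$ for all $x,y\in\partial X$, then $X$ is the round hemisphere.
\end{cor}

\subsection{Outline of the proof}
Suppose that the eigenvalue in Theorem \ref{thm:comp} is positive for some $g$, and try to maximize it over $g$, with a penalty that stops the metric from shrinking. A smooth maximizer would satisfy $\Ric+\nabla^2\phi\ge(n-1)g_0$, where $e^{-\phi/2}$ is the first eigenfunction. Let $\gamma$ be its shortest loop with $w(\gamma)\ne0$, and let $\ell$ be the length of $\gamma$. Average the second variation formula over the base point, as in Green's theorem \cite{Gre}. The Hessian term integrates to zero, so
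\[
\int_\gamma g_0(\gamma',\gamma')\,ds\le\frac1{n-1}\int_\gamma\Ric(\gamma',\gamma')\,ds\le\frac{\pi^2}{\ell}.
\]
By the Cauchy--Schwarz inequality, the $g_0$-length of $\gamma$ is at most $\pi$. This is an obstruction to prescribing the Ricci tensor, in the spirit of DeTurck--Koiso \cite{DK}.

There are two difficulties. First, a maximizer need not exist. We work with a maximizing sequence, and show that its heat semigroups satisfy the gradient estimates of Bakry--Ledoux type \cite{BL} that the Ricci bound would give, up to errors that vanish in $L^1$. We then carry out the second variation in a limit space, by running the heat flow for a time that varies along the loop. Space-time estimates of this kind appear in Kuwada \cite{Ku}.

Second, the eigenfunction may concentrate on a part of $M$ that has no non-trivial loops. We therefore add the energy of an odd map to a sphere to the functional. A slicing by one-sided hypersurfaces shows that this energy cannot be negligible. On the other hand, it can be made negligible if the limit space has no short loops.

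The functional is a version of the expander entropy \cite{Pe,FIN}, coupled to a map as in \cite{Mu}. Graph deformations that preserve a weighted measure, and a degree estimate for maps to a cube in terms of weighted scalar curvature, appear in the work \cite{O2} on simplicial volume. Proposition \ref{prop:slice} is a one-sided, mod $2$ relative of that estimate.

\subsection{Discussion}
The condition $w^n\ne0$ is used only in Proposition \ref{prop:slice}. We expect Theorem \ref{thm:main} to hold for the ordinary systole of every essential manifold, but we do not prove this.

\subsection{Organization}
Section 2 sets up the variational problem. Section 3 proves the estimates along a maximizing sequence. Section 4 studies the shortest loop in the limit. Section 5 proves the main results. The slicing is constructed in Appendix A.

\section{Preliminaries}

\subsection{Weighted scalar curvature}
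For a function $\phi$ we write
\[
R^\phi=R+2\Delta\phi-|\nabla\phi|^2,\qquad \Ric_\phi=\Ric+\nabla^2\phi,\qquad \dv_\phi Y=e^\phi\dv(e^{-\phi}Y),
\]
and $L=\dv_\phi\nabla$. If $\psi=\zeta e^{-\phi/2}$ has compact support, then
\begin{equation}\label{eq:gs}
\int(4|\nabla\psi|^2+R\psi^2)\,dv=\int(4|\nabla\zeta|^2+R^\phi\zeta^2)e^{-\phi}dv .
\end{equation}
Let $\Sigma$ be a hypersurface with unit normal $\nu$, and put $H_\phi=H-\partial_\nu\phi$. The Gauss equation, and the variation of $H_\phi$ under the normal speed $\zeta$, read
\begin{equation}\label{eq:gauss}
\begin{aligned}
R^\phi&=R^\phi_\Sigma+2\Ric_\phi(\nu,\nu)+|\II|^2-H_\phi^2,\\
\dot H_\phi&=-L_\Sigma\zeta-\big(|\II|^2+\Ric_\phi(\nu,\nu)\big)\zeta .
\end{aligned}
\end{equation}

Let $\tM$ be the double cover defined by $w$, with deck transformation $\iota$. A function on $\tM$ is \emph{odd} if it changes sign under $\iota$. We identify even functions with functions on $M$. The letter $F$ always denotes a smooth odd map from $\tM$ to the unit sphere of a Euclidean space of any dimension. Such maps exist, by a partition of unity. The following inequality is proved in Appendix A.

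\begin{prop}\label{prop:slice}
For all $g$, $\phi$, $F$ and $t>0$,
\[
\int_M\exp\big(-tR^\phi+n|dF|+2nt|dF|^2\big)\,dv_g\ge1 .
\]
\end{prop}

\subsection{Comparison set-up}
Until the end of Section 5.1 we assume that Theorem \ref{thm:comp} fails for a metric $g_*$. After enlarging $g_0$ slightly, we may assume that $\sys_w(g_0)>\pi$.

Fix an odd map $F_*$. Embed $(M,g_0-\varepsilon^2dF_*\cdot dF_*)$ isometrically in a Euclidean space and append the coordinates $\varepsilon F_*$. This gives an isometric embedding $f:(\tM,g_0)\to\mathbb R^K$ with $f\circ\iota=Of$, where $O$ is an orthogonal involution. By nearest point projection, there are $\ell_0>\pi$ and $\theta_0>0$ such that
\begin{equation}\label{eq:tube}
\text{a path within $\theta_0$ of $f(\tM)$ from $y$ to $Oy$ has length at least $\ell_0$.}
\end{equation}

Put $e=|df|_g^2=\tr_gg_0$ and $e_F=|dF|_g^2$. Rescale $g_*$ so that $e,e_{F_*}\le1$ for this metric. Then choose $\lambda\in(0,1]$ so that its eigenvalue in Theorem \ref{thm:comp} is at least $5\lambda$.

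We use two constants. The constant $B\ge2n+1$ is fixed in Section 4, in terms of $n,f,\ell_0,\theta_0$ only. The small constant $\kappa\in(0,1]$ is fixed last.

Let $\Upsilon:[0,\infty)\to[0,2]$ be smooth and concave, with $\Upsilon(s)=s$ for $s\le1$ and $\Upsilon$ constant for $s\ge2$. For $A\in[\lambda,B]$ and $\beta\in[0,\lambda]$ define
\begin{gather*}
\cP=(B+\beta)e-(B-n+1)\Upsilon(e)+Be_F-(B-A)\Upsilon(e_F),\\
\mu(g,F,A,\beta)=\inf_{\int\psi^2=1}\int_M\big(4|\nabla\psi|^2+(R-\cP)\psi^2+\kappa\psi^2\log\psi^2\big)\,dv_g .
\end{gather*}
The functional is coercive, and it is strictly convex in $\psi^2$. So it has a unique positive minimizer $e^{-\phi/2}$. This minimizer is smooth and satisfies
\begin{equation}\label{eq:EL}
R^\phi=\cP+\kappa\phi+\mu .
\end{equation}

\subsection{The maximizing sequence}
We have $\cP\ge Be_F-2B$, and $\cP\ge Be_F$ when $A=B$. Insert \eqref{eq:EL} in Proposition \ref{prop:slice} with $t=1/\kappa$. This gives $\mu\le2B+n^2\kappa^2/4$ in general, and $\mu\le n^2\kappa^2/4$ when $A=B$. By Jensen's inequality, $\mu(g_*,F_*,\lambda,\beta)\ge3\lambda-\kappa\log\mathrm{Vol}(g_*)$. So for small $\kappa$,
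\[
\mu\le2B+1,\qquad \mu(g,F,B,\beta)\le\lambda/2,\qquad \mu(g_*,F_*,\lambda,\beta)\ge2\lambda .
\]

Choose $(g_j,F_j,A_j,\beta_j)$ that come within $\varepsilon_j\to0$ of the supremum of
\[
\mu+\frac\lambda BA+\frac{20B}\lambda\beta ,
\]
with $(A_j,\beta_j)$ optimal for $(g_j,F_j)$. The bounds above show that $\mu$ stays bounded, and that $A_j<B$ and $\beta_j\ge\lambda/2$ for large $j$.

From now on we omit the index $j$ and lift everything to $\tM$. Integrals without a displayed measure are taken against the probability measure $m$ proportional to $e^{-\phi}dv_g$. Differentiating in $A$ and $\beta$ gives
\begin{equation}\label{eq:energy}
\int\Upsilon(e_F)\ge\frac\lambda B,\qquad \int e\le\frac{20B}\lambda .
\end{equation}

Let $S=\partial_e\cP\,g_0+\partial_{e_F}\cP\,dF\cdot dF$ be the derivative of $\cP$ with respect to $g^{-1}$, and put
\[
E=\Ric_\phi-S+\tfrac\kappa2g .
\]
The function $\tr S-\cP$ is uniformly bounded. Moreover,
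\begin{equation}\label{eq:S}
S-\tfrac\kappa2g\ge\alpha g_0-\kappa_\alpha g\quad\text{for }(\alpha,\kappa_\alpha)=(n-1,\tfrac\kappa2)\text{ and for }(B,2B+\tfrac\kappa2).
\end{equation}

\subsection{Conventions}
A function now means a sequence of functions, one for each $j$, and bounds are uniform in $j$. Limits in $j$ are taken along a fixed non-principal ultrafilter. We write
\[
X\lesssim Y\quad\text{if}\quad\lim\int(X-Y)_+=0 .
\]
If $|X|\lesssim C$, we identify $X$ with a bounded truncation. Our estimates allow the time parameters to depend on $j$. So they are uniform on compact sets of times, and may be integrated in time. In Section 3, constants may depend on $B$ and $\kappa$ unless we say otherwise.

Let $P_t=e^{tL}$ and $J_\Lambda=\Lambda(\Lambda-L)^{-1}$. Let $\cD$ be the class of smooth $u$ with $u$ and $Lu$ bounded, and let $\cD^2=\{u\in\cD:Lu\in\cD\}$. A function $Q\ge0$ is \emph{form bounded} if $\int Q\zeta^2\le C\int(|\nabla\zeta|^2+\zeta^2)$ for all $\zeta$. For $u\in\cD$, integration by parts shows that $|\nabla u|^2$ is form bounded, and that for $0\le\chi\le1$,
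\begin{equation}\label{eq:cacc}
\int(1-\chi)|\nabla u|^2\le C\|\nabla\chi\|_2+C\int(1-\chi).
\end{equation}
A smooth function $\chi$ with values in $[0,1]$ is a \emph{negligible cutoff} if $\int(|\nabla\chi|^2+1-\chi)\to0$.

\section{Local estimates}

\subsection{First variation}

\begin{lem}\label{lem:var}
Let $k$ be a smooth symmetric $2$-tensor on $M$ with $|k|\le1/10$. Then there is $\zeta>0$ with $\int\zeta^2=1$ such that
\[
\int\Big(|\nabla\zeta|^2+\kappa(\zeta-1)^2-\ip Ek\zeta^2+2\zeta\,k(\nabla\phi,\nabla\zeta)-C(|\nabla k|^2+|k|^2)\zeta^2\Big)\le\varepsilon_j .
\]
\end{lem}

\begin{proof}
Define $g'^{-1}=g^{-1}-k$. Write the measure that realizes $\mu(g',F,A,\beta)$ as $\zeta^2m=e^{-\phi_1}dv_g=e^{-\phi'}dv_{g'}$. Let $\Gamma=O(|\nabla k|)$ be the difference of the two connections. Its trace is $d(\phi'-\phi_1)$, so
\[
\Ric'_{\phi'}=\Ric_{\phi_1}+\dv_{\phi_1}\Gamma+\Gamma*\Gamma .
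\]
For $\psi=e^{-\phi/2}$, the left side of \eqref{eq:gs} equals $\int\tr\Ric_\phi\,e^{-\phi}dv$. Pass from $g$ to $g'$ with the measure $\zeta^2m$ fixed. After an integration by parts, this term changes by
\[
-\int\ip{\Ric_{\phi_1}}k\zeta^2+O\Big(\int|\nabla k|^2\zeta^2\Big).
\]
Here $\Ric_{\phi_1}=\Ric_\phi-2\nabla^2\log\zeta$, and
\[
2\int\ip{\nabla^2\log\zeta}k\zeta^2=\int\Big(2\zeta\,k(\nabla\phi,\nabla\zeta)-2\zeta\ip{\dv k}{\nabla\zeta}-4k(\nabla\zeta,\nabla\zeta)\Big).
\]
Also $\cP(g')=\cP-\ip Sk+O(|k|^2)$ and $\phi'=\phi_1+\frac12\tr k+O(|k|^2)$.

By \eqref{eq:gs} and \eqref{eq:EL}, the value of the functional at $(g,\zeta^2m)$ is $\mu+\int(4|\nabla\zeta|^2+\kappa\zeta^2\log\zeta^2)$. Its value at $(g',\zeta^2m)$ is at most $\mu+\varepsilon_j$. The lemma follows from Young's inequality and $\zeta^2\log\zeta^2-\zeta^2+1\ge(\zeta-1)^2$.
\end{proof}

\begin{lem}\label{lem:crit}
Let $k$ be a bounded smooth symmetric $2$-tensor on $\tM$ with $-\ip Ek\ge H+\dv_\phi Y$. If $|\nabla k|^2+|k|^2|\nabla\phi|^2+|Y|^2+|H|$ is form bounded, then $\lim\int H\le0$.
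\end{lem}

\begin{proof}
Averaging over $\iota$, we may assume that the data are defined on $M$. Put $\|u\|^2=\int(|\nabla u|^2+\kappa u^2)$. Apply Lemma \ref{lem:var} to $\delta k$, where $\delta>0$ is small. Integration by parts and Young's inequality give
\begin{equation}\label{eq:small}
\tfrac12\|\zeta-1\|^2+\delta\int H\zeta^2\le\varepsilon_j+C\delta^2 .
\end{equation}
Since $|H|$ is form bounded, $|\int H(\zeta^2-1)|\le C\|\zeta-1\|+C\|\zeta-1\|^2$. Hence $\delta\int H\le\varepsilon_j+C\delta^2$. Let $j\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{lem}\label{lem:weight}
There are an even function $\bar\phi\in\cD$ and a negligible cutoff $\chi$ such that $\int_{\spt\chi}|\nabla\phi-\nabla\bar\phi|^2\to0$.
\end{lem}

\begin{proof}
We have $\tr\Ric_\phi=R^\phi-L\phi$. So \eqref{eq:EL} gives $\tr E=(\kappa-L)\phi-h$, where $h=\tr S-\cP-\mu-n\kappa/2$ is bounded. Put $\bar\phi=(\kappa-L)^{-1}h$ and $y=\phi-\bar\phi$. Then $\tr E=(\kappa-L)y$.

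Apply Lemma \ref{lem:var} to $k=-\delta(\arctan y)g$ with $\delta=\sqrt{\varepsilon_j}$, and integrate the term $Ly$ by parts. The terms linear in $\nabla\zeta$ add up to $-2\delta(\arctan y)\zeta\ip{\nabla\bar\phi}{\nabla\zeta}$. Since $|\nabla\bar\phi|^2$ is form bounded,
\[
\tfrac14\|\zeta-1\|^2+\frac\delta2\int\Big(\kappa y\arctan y+\frac{|\nabla y|^2}{1+y^2}\Big)\zeta^2\le C\delta^2 .
\]
Let $\chi$ be a smooth function of $(\zeta,y)$ that is supported in $\{\zeta\ge\frac14,\ |y|\le2\}$ and equals $1$ on $\{\zeta\ge\frac12,\ |y|\le1\}$.
\end{proof}

\subsection{Approximation by graphs}
To use Lemma \ref{lem:crit} in the Bochner formula we need a bound on Hessians. We obtain it from a finite deformation of the metric, based on the Schoen--Yau identity for Jang's equation \cite{SY}. See \cite[Section 3]{O2} for its weighted form.

\begin{lem}\label{lem:graph}
Let $p\in\cD$, and suppose that $p_1=Lp+a\cdot f\in\cD$ for a bounded vector $a\in\mathbb R^K$. Then there are a smooth function $v$ and a negligible cutoff $\chi$ such that
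\begin{gather*}
\int_{\spt\chi}\big(|\nabla^2v|^2+|\nabla\phi|^2\big)\le C,\\
\int\chi^2\big(|\nabla v-\nabla p|^2+|Lv-Lp|^2+|\nabla\phi-\nabla\bar\phi|^2\big)\to0 .
\end{gather*}
\end{lem}

\begin{proof}
We treat the even and odd parts of $p$ separately. At the end we add the two approximations, and multiply their cutoffs with the cutoff of Lemma \ref{lem:weight}. So we assume that $p$, $p_1$ and $a\cdot f$ have the same parity.

Put $\delta=\sqrt{\varepsilon_j}$ and
\[
u_1=p-\tfrac12p_1,\qquad u_0=u_1+\tfrac12a\cdot f=p-\tfrac12Lp,\qquad \phi_1=\phi+2\delta u_1^2 .
\]
Since $u_1\in\cD$, we have $R^{\phi_1}\ge R^\phi+4\delta|\nabla u_1|^2-C\delta$. Consider the equation
\begin{equation}\label{eq:jang}
\dv_{\phi_1}(\nabla v/W)=2(v-u_0),\qquad W=\sqrt{1+\delta|\nabla v|^2}.
\end{equation}
The graph of $\sqrt\delta\,v$ in $\tM\times\mathbb R$ has metric $g'=g+\delta\,dv^2$. Its weighted mean curvature for the upward normal is $-2\sqrt\delta(v-u_0)$. Vertical translation has normal speed $1/W$, so \eqref{eq:gauss} gives
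\begin{equation}\label{eq:jacobi}
-WL_\Sigma(W^{-1})=|\II|^2+\Ric_{\phi_1}(\nu,\nu)+\frac{2\delta}W\ip{\nabla v-\nabla u_0}{\nabla v}.
\end{equation}
The maximum principle gives $|v|\le\sup|u_0|$. For each fixed $j$, evaluating \eqref{eq:jacobi} at a maximum of $W$ bounds the gradient. So \eqref{eq:jang} has a smooth solution, by the continuity method. The solution is unique, so it has the parity of $p$, and $g'$ descends to $M$.

Put $\phi'=\phi_1+\log W$, so that $e^{-\phi'}dv_{g'}=e^{-\phi_1}dv_g$. By \eqref{eq:gauss} and \eqref{eq:jacobi},
\begin{align*}
R^{\phi'}_{g'}&\ge R^{\phi_1}+|\II|^2+\frac{4\delta}W\ip{\nabla v-\nabla u_0}{\nabla v}\\
&\ge R^\phi+|\II|^2+2(W-1)-\delta|a|^2e-C\delta .
\end{align*}
Let $\cP'$ be the potential for $g'$ and $\beta'=\beta-\delta|a|^2$. Since $g'\ge g$, we have $\cP'\le\cP-\delta|a|^2e$. Hence
\[
R^{\phi'}_{g'}-\cP'-\kappa\phi'\ge\mu+|\II|^2+W-1-C\delta .
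\]
Near maximality gives $\mu(g',F,A,\beta')\le\mu+C\delta$. Write the minimizer for these data as $\zeta e^{-\phi'/2}$. Then
\[
\int\Big(|\nabla\zeta|^2_{g'}+(\zeta-1)^2+(|\II|^2+W-1)\zeta^2\Big)\le C\delta .
\]

On $U=\{\zeta\ge\frac14,\ \sqrt\delta|\nabla v|^2\le2\}$ the metrics $g$ and $g'$ are comparable, and $|\II|^2\ge\frac\delta2|\nabla^2v|^2$. So $\int_U|\nabla^2v|^2\le C$. Let $\chi$ be a smooth function of $\zeta$ and $\sqrt\delta|\nabla v|^2$ that is supported in $U$, and equals $1$ where $\zeta\ge\frac12$ and $\sqrt\delta|\nabla v|^2\le1$. Then $\int(1-\chi)\le C\sqrt\delta$ and $|\nabla\chi|\le C|\nabla\zeta|+C\delta^{1/4}|\nabla^2v|$. So $\chi$ is negligible.

Equation \eqref{eq:jang} can be written as
\[
Lv=2W(v-u_0)+\delta W^{-2}\nabla^2v(\nabla v,\nabla v)+4\delta u_1\ip{\nabla u_1}{\nabla v}.
\]
Since $Lp=2(p-u_0)$, it follows that $(L-2)(v-p)\to0$ in $L^2(U)$. Test this with $\chi^2(v-p)$, and recall that $v-p$ is bounded. We get $\int\chi^2(|\nabla(v-p)|^2+(v-p)^2)\to0$, and then $\int\chi^2|L(v-p)|^2\to0$.
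\end{proof}

\subsection{The Bochner inequality}
Let $\Theta(|\xi|)$ be a smooth function of $\xi\in\mathbb R^n$ that vanishes at $0$, and whose Hessian lies between two positive constants. Put
\[
\Xi(q)=\Big(\frac{(n-1)q}{\Theta'(q)}+\frac1{\Theta''(q)}\Big)^{-1}.
\]
Let $c\in\mathbb R$, and let $a:[0,\tau]\to\mathbb R^K$ be smooth with $a(0)=0$. We consider the solution of
\begin{equation}\label{eq:heat}
\partial_\sigma p=Lp+a(\sigma)\cdot f+c\bar\phi,\qquad p(0)\in\cD^2 .
\end{equation}
Write $q=q_\sigma=|\nabla p(\sigma)|$ and $D=Lp+\ip{\nabla\bar\phi}{\nabla p}$.

\begin{prop}\label{prop:boch}
Let $(\alpha,\kappa_\alpha)$ be as in \eqref{eq:S}, let $\Lambda_0\ge0$, and put
\[
\cR=\frac{\Theta'(q)}q\Big(\frac{|a|^2}{4\alpha}+\kappa_\alpha q^2\Big)-\min\{\Lambda_0,\Xi(q)D^2\}.
\]
Then for $0\le\sigma_0<\tau$,
\[
\Theta(q_\tau)\lesssim P_{\tau-\sigma_0}\Theta(q_{\sigma_0})+\int_{\sigma_0}^\tau P_{\tau-\sigma}\Big(\cR+c\,\frac{\Theta'(q)}q\ip{\nabla\bar\phi}{\nabla p}\Big)d\sigma .
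\]
\end{prop}

\begin{proof}
Integrating by parts in Duhamel's formula shows that $p$ and $p_1=Lp+a\cdot f$ lie in $\cD$, uniformly in $\sigma$. Fix a time and a function $\omega\ge0$ in $\cD$. We first prove that
\begin{equation}\label{eq:static}
\lim\int H(p)\le0,\qquad H(p)=\omega\,\frac{\Theta'(q)}q\ip{\nabla p}{\nabla p_1}-\Theta(q)L\omega-\omega\cR .
\end{equation}

\emph{Step 1: a pointwise inequality.} Take $v$ and $\chi$ from Lemma \ref{lem:graph}. Let $H(v)$ be the expression $H(p)$ with $\nabla v$ in place of $\nabla p$ and $\Delta v$ in place of $D$. In Steps 1 and 2, $q=|\nabla v|$. Put $X=\Theta'(q)\nabla v/q$ and $r=Lv-Lp$. The Bochner formula reads
\[
L\Theta=\ip X{\nabla Lv}+\Ric_\phi(X,\nabla v)+\sum_iD^2\Theta(\nabla_i\nabla v,\nabla_i\nabla v).
\]
The eigenvalues of $D^2\Theta$ are $\Theta''$, and $\Theta'/q$ with multiplicity $n-1$. So the last sum is at least $\Xi(q)(\Delta v)^2$. By \eqref{eq:S},
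\[
(S-\tfrac\kappa2g)(X,\nabla v)-a\cdot df(X)\ge-\frac{\Theta'}q\Big(\frac{|a|^2}{4\alpha}+\kappa_\alpha q^2\Big).
\]
Since $Lv=p_1-a\cdot f+r$, we obtain
\begin{equation}\label{eq:point}
-\omega E(X,\nabla v)\ge H(v)-r\dv_\phi(\omega X)+\dv_\phi Y,\qquad Y=\Theta\nabla\omega-\omega\nabla\Theta+\omega rX .
\end{equation}

\emph{Step 2: cutoffs.} Let $\chi_N$ be a smooth function of $q$ that equals $1$ for $q\le N$, vanishes for $q\ge N^2$, and has $|\nabla\chi_N|\le2|\nabla^2v|/(q\log N)$.

Choose a smooth $Q\ge1+|\nabla\chi|^2+(|\nabla^2v|^2+|\nabla\phi|^2)1_{\spt\chi}$ with $\int Q\le C$, and put $z=(1-L)^{-1}Q$. Let $\chi'$ be a smooth function of $z/N'$ that equals $1$ for $z\le N'$ and vanishes for $z\ge2N'$. Testing the equation for $z$ with $\min(z,2N')$ gives $\int(|\nabla\chi'|^2+1-\chi')\le C/N'$. The function $y=\log(N'+z)$ satisfies $-Ly\ge Q/(N'+z)-1+|\nabla y|^2$, so
\[
\int\Big(\frac Q{N'+z}+\frac12|\nabla y|^2\Big)\zeta^2\le\int(2|\nabla\zeta|^2+\zeta^2).
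\]
Thus $Q1_{\spt\chi'}$ and $|\nabla\chi'|^2$ are form bounded.

Put $\varpi=\chi^2\chi_N\chi'$ and multiply \eqref{eq:point} by $\varpi$. For fixed $N$ and $N'$, Lemma \ref{lem:crit} applies to $k=\varpi\omega X\otimes\nabla v$. Since $\chi r\to0$ in $L^2$, it gives
\[
\lim\int\varpi H(v)\le\lim\int|\nabla\varpi||Y|\le\frac C{\log N}+\frac{C(N)}{\sqrt{N'}} .
\]
Here we used $|Y|\le C(q^2|\nabla\omega|+q|\nabla^2v|+q|r|)$. We also used that $\lim\int\chi^2\min(q,N^2)^2|\nabla\omega|^2$ is bounded independently of $N$, because $|\nabla\omega|^2$ is form bounded.

By Lemma \ref{lem:graph}, $\Delta v-D\to0$ in measure, and $\varpi(H(v)-H(p))\to0$ in $L^1$. By \eqref{eq:cacc}, $\lim\int(1-\varpi)|H(p)|$ tends to zero as $N,N'\to\infty$. Letting $N'\to\infty$ and then $N\to\infty$ proves \eqref{eq:static}.

\emph{Step 3: integration in time.} Apply \eqref{eq:static} with $P_{\tau-\sigma}\omega$ in place of $\omega$, and integrate the derivative of $\int\Theta(q_\sigma)P_{\tau-\sigma}\omega$. This gives the asserted inequality when it is tested against any $\omega\ge0$ in $\cD$.

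Call a function \emph{tame} if it can be approximated arbitrarily well in $L^1$, in the limit, by bounded functions of bounded energy. If $T$ is tame, then $\lim\|J_\Lambda T-T\|_1\to0$ as $\Lambda\to\infty$. So if $\lim\int\omega T\le0$ for all $\omega\ge0$ in $\cD$, the choice $\omega=J_\Lambda1_{\{T>0\}}$ shows that $T\lesssim0$.

The function $\Theta(|\nabla p|)$ is tame, since $\varpi\Theta(|\nabla v|)$ approximates it. In particular $|\nabla p|^2$ is uniformly integrable. For $t>0$, the operator $P_t$ maps uniformly integrable functions to tame ones. So both sides of the inequality are tame, and the proof is complete.
\end{proof}

\begin{cor}\label{cor:heat}
\begin{enumerate}
\item If $h$ is bounded and $0<t\le1/\kappa$, then
\[
t|\nabla P_th|^2\lesssim2\big(P_t(h^2)-(P_th)^2\big).
\]
Hence $|\nabla u|^2\lesssim C$ for each $u\in\cD$. We fix $b\ge1$ with $|\nabla\bar\phi|^2\lesssim b^2$ and $|L\bar\phi|\le b^2$.
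\item If $u$ is bounded and $|\nabla u|^2\lesssim1$, then $|\nabla P_tu|^2\lesssim e^{\kappa t}$. If also $t\le b^{-2}$, then $|LP_tu|\lesssim C_nt^{-1/2}$, where $C_n$ depends only on $n$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $\Theta=q^2/2$, $\alpha=n-1$, $a=0$ and $c=0$. Proposition \ref{prop:boch} and Gronwall's inequality give
\begin{equation}\label{eq:BE}
q_t^2\lesssim e^{\kappa(t-\sigma)}P_{t-\sigma}q_\sigma^2 .
\end{equation}
For $h\in\cD^2$, assertion (1) follows from the identity
\begin{equation}\label{eq:variance}
P_t(h^2)-(P_th)^2=2\int_0^tP_{t-\sigma}|\nabla P_\sigma h|^2d\sigma .
\end{equation}
For general $h$, apply this to $J_\Lambda^2h$ and let $\Lambda\to\infty$. The convergence is uniform in $j$ by the spectral theorem. For $u\in\cD$, write $u=J_1(u-Lu)$.

For (2), let $\omega\ge0$ lie in $\cD$ and put $u'=J_\Lambda u$. Then
\[
\int\omega\ip{\nabla u'}{\nabla(u-u')}=\Lambda\int\omega(u-u')^2-\int(u-u')\ip{\nabla\omega}{\nabla u'}\ge-C\Lambda^{-1/2}-o(1).
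\]
Using this twice gives $\lim\int\omega(|\nabla J_\Lambda^2u|^2-1)\le C\Lambda^{-1/2}$. Replace $\omega$ by $P_t\omega$, apply \eqref{eq:BE} to $J_\Lambda^2u$, and let $\Lambda\to\infty$. Since $|\nabla P_tu|^2$ is tame, this proves the gradient bound.

For the last bound we may therefore assume that $u\in\cD^2$. Here $\Xi=1/n$, so Proposition \ref{prop:boch} with large $\Lambda_0$ gives $\int_0^tP_{t-\sigma}D^2d\sigma\lesssim C_n$. Now use $tLP_tu=\int_0^tP_{t-\sigma}Lp\,d\sigma$, the bound $|Lp|\lesssim|D|+2b$, and the Cauchy--Schwarz inequality.
\end{proof}

\section{The shortest loop}
In this section, constants $C$ depend only on $n,f,\ell_0,\theta_0$. In particular they do not depend on $B$, $\kappa$ or $b$.

\subsection{The limit space}
Bounded functions, modulo those with $\lim\int|u|=0$, form the real part of a commutative $C^*$-algebra. We write it as $C(Z)$, where $Z$ is a compact Hausdorff space. Its order relation is $\lesssim$, and $\iota$ acts on $Z$.

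An element of $C(Z)$ is \emph{$k$-Lipschitz} if it has a representative with $|\nabla u|^2\lesssim k^2$. This class is closed under maxima and minima. Define
\[
d(x,y)=\sup\{u(x)-u(y):u\text{ is $1$-Lipschitz}\},\qquad \ell=\inf_{x\in Z}d(x,\iota x).
\]
Then $d$ is a lower semicontinuous pseudo-metric with values in $[0,\infty]$.

\begin{lem}\label{lem:geo}
\begin{enumerate}
\item If $0<\ell<\infty$, there is a $1$-Lipschitz curve $\gamma:\mathbb R\to(Z,d)$ with $\gamma(s+\ell)=\iota\gamma(s)$.
\item If $v$ and $H$ are Lipschitz and $|\nabla v|\lesssim H$, then $|(v\circ\gamma)'|\le H\circ\gamma$ almost everywhere.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The infimum $\ell$ is attained and $d$ is complete, by compactness and lower semicontinuity. So it suffices to show that points $x,y$ at finite distance have a midpoint. Suppose not. By compactness, there are $1$-Lipschitz functions $u,v\ge0$ and a number $r>d(x,y)/2$ with $u(x)=v(y)=0$ and $\max(u,v)>r$ on $Z$. Then $\min(u,r)-\min(v,r)$ is $1$-Lipschitz. It takes the values $-r$ at $x$ and $r$ at $y$, which is a contradiction.

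(2) Let $x\in Z$ and $k>H(x)$. Put $\varrho=\varepsilon(k-H)_+$, with $\varepsilon>0$ so small that $\varrho$ is $k$-Lipschitz. Then $\max(-\varrho,\min(v-v(x),\varrho))$ is $k$-Lipschitz, and it agrees with $v-v(x)$ on a small $d$-ball about $x$.
\end{proof}

\subsection{Smoothing the embedding}
The map $f$ need not be Lipschitz in the limit. The large coefficient $B$ in the potential gives a substitute.

\begin{lem}\label{lem:bmo}
Put $\theta=CB^{-1/4}$, for a suitable $C$. There is $t_0\in(0,b^{-2}]$ such that for $0<t\le t_0$ and $a\in C_c^\infty((0,t);\mathbb R^K)$,
\[
\Big|\nabla\int_0^ta(\sigma)\cdot P_\sigma f\,d\sigma\Big|^2\lesssim\theta^2\|a\|_{L^2}^2,\qquad \dist(P_tf,f(\tM))\lesssim\theta,\qquad |tLP_tf|\lesssim\theta .
\]
\end{lem}

\begin{proof}
Use Proposition \ref{prop:boch} with $\Theta=q^2/2$, $\alpha=B$, $c=0$ and $p(0)=0$. For $t\le1/B$, Gronwall's inequality gives the first estimate with $C/B$ in place of $\theta^2$. By \eqref{eq:energy} it extends to all $a\in L^2$.

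Apply this to the linear combinations of a finite orthonormal family of functions $a$. At each point the gradients form a matrix of rank at most $n$. So its squared Hilbert--Schmidt norm is at most $n$ times its squared operator norm. The map $\sigma\mapsto dP_\sigma f$ is bounded in $L^2$ by \eqref{eq:energy}, and it is equicontinuous for $\sigma$ away from $0$. Parseval's identity therefore gives
\[
\int_0^{1/B}|dP_\sigma f|^2d\sigma\lesssim C/B .
\]

Put $V_t=P_t|f|^2-|P_tf|^2$. By \eqref{eq:variance}, for large $\Lambda$,
\[
\int_0^\infty\Lambda e^{-\Lambda t}V_t\,dt=2J_\Lambda\int_0^\infty e^{-\Lambda\sigma}|dP_\sigma f|^2d\sigma\lesssim C/B .
\]
The part $\sigma\ge1/B$ is controlled here by Corollary \ref{cor:heat}(1). The two parts of that corollary also give $|tLP_th|\lesssim C\sup|h|$ for $t\le b^{-2}$, and hence $|t\,\partial_tV_t|\lesssim C$. So the bound on the averages implies that $V_t\lesssim CB^{-1/2}$ for all small $t$.

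Since $\dist(P_tf,f(\tM))^2\le V_t$, the second estimate follows. By Corollary \ref{cor:heat}(1), $t|dP_{t/2}f|^2\lesssim CB^{-1/2}$. The third estimate now follows from Corollary \ref{cor:heat}(2).
\end{proof}

We require that $\theta<\theta_0$. By \eqref{eq:tube}, $O$ has no fixed point within $\theta_0$ of $f(\tM)$. So the Lipschitz map $P_{t_0}f$ separates $x$ from $\iota x$, and $\ell>0$.

\subsection{Second variation}
From now on $\alpha=n-1$. Since $\ell_0>\pi$, we can fix $\delta\in(0,\frac12)$ with
\[
c_*=(\alpha-8\alpha^2\delta)\ell_0^2-(\alpha+5\delta)\pi^2>0 .
\]

\begin{prop}\label{prop:key}
The following holds if $B$ is large, in terms of $n,f,\ell_0,\theta_0$ only. Let $p$ solve \eqref{eq:heat} on $[0,\tau]$ with $p(0)=u$ and $|\nabla u|^2\lesssim1$. Suppose that $\tau\le t_0$, $\|a\|_{L^2}\le3\alpha\theta$ and $\tau(b^2+c^2)\le\theta^2$. Then
\[
q_\tau\lesssim1-c\tau LP_\tau u+\Big(\frac1{4\alpha}+2\delta\Big)\|a\|^2_{L^2}+\frac{\alpha+5\delta}4c^2\tau+\frac{\kappa\tau}2+C\big(\tau(b^2+c^2)\big)^{3/2}.
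\]
\end{prop}

\begin{proof}
Put $\eta=\|a\|_{L^2}^2+\tau(b^2+c^2)$, so that $\eta\le C\theta^2$. Duhamel's formula, Corollary \ref{cor:heat} and Lemma \ref{lem:bmo} give $q_\sigma\lesssim1+C\sqrt\eta\le2$. Proposition \ref{prop:boch} with $\Theta=q^2/2$ then gives $q_\tau^2\lesssim P_{\tau-\sigma}q_\sigma^2+C\eta$. Hence
\begin{equation}\label{eq:deficit}
P_{\tau-\sigma}|1-q_\sigma|\lesssim1-q_\tau^2+C\sqrt\eta .
\end{equation}

Next take $\Theta=(1-\delta)q^k/k+\delta q^2/2$ on $[0,2]$, where the even integer $k$ is so large that $\Theta''(1)\ge1/\delta$. Then $\Theta'(1)=1$ and $1/\Xi(1)\le\alpha+\delta$. We use $-\Xi D^2\le-cD+c^2/(4\Xi)$. At $q=1$, the drift term in $-cD$ cancels the term produced by the source $c\bar\phi$. So for large $\Lambda_0$, the function to which $P_{\tau-\sigma}$ is applied in Proposition \ref{prop:boch} is
\[
\lesssim-cLp+\frac{|a|^2}{4\alpha}+\frac{\alpha+\delta}4c^2+\frac\kappa2+C(|a|^2+b^2+c^2)|1-q| .
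\]
By convexity, $q_\tau-1\le\Theta(q_\tau)-\Theta(1)$. With \eqref{eq:deficit} we get
\[
q_\tau\lesssim1+T+C\eta\big((1-q_\tau)_++\sqrt\eta\big),
\]
where
\[
T=-c\int_0^\tau P_{\tau-\sigma}Lp\,d\sigma+\frac{\|a\|_{L^2}^2}{4\alpha}+\frac{\alpha+\delta}4c^2\tau+\frac{\kappa\tau}2 .
\]

By Duhamel's formula,
\[
\int_0^\tau P_{\tau-\sigma}Lp\,d\sigma=\tau LP_\tau u+\int_0^\tau(\tau-\sigma)LP_{\tau-\sigma}\big(a(\sigma)\cdot f+c\bar\phi\big)d\sigma .
\]
By Lemma \ref{lem:bmo}, $|c|$ times the absolute value of the last integral is $\lesssim\theta(\|a\|_{L^2}^2+c^2\tau)+\eta^2$. With Corollary \ref{cor:heat}(2), this gives $|T|\lesssim C_0\sqrt\eta$ for a constant $C_0$ of the same kind as $C$.

Where $q_\tau\le1-C_0\sqrt\eta$, we trivially have $q_\tau\lesssim1+T$. Elsewhere $(1-q_\tau)_+\le C_0\sqrt\eta$. So in both cases $q_\tau\lesssim1+T+C\eta^{3/2}$. The assertion follows once $\theta\le\delta$ and $C\theta\le\delta$.
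\end{proof}

We now fix $B$ as in Proposition \ref{prop:key}.

\begin{prop}\label{prop:long}
We have $\kappa\ell^2\ge2c_*$.
\end{prop}

\begin{proof}
Assume that $\ell<\infty$, and take $\gamma$ from Lemma \ref{lem:geo}. Put
\[
I(s,\tau)=\int_0^\tau|(P_\sigma f\circ\gamma)'(s)|^2d\sigma,\qquad \Phi(s,\tau)=\int_0^\tau(P_\sigma\bar\phi\circ\gamma)'(s)\,d\sigma .
\]
Both functions are $\ell$-periodic in $s$. Let $\tau\le t_0$. The first estimate of Lemma \ref{lem:bmo} gives $I\le\theta^2$, by duality. By the second estimate and \eqref{eq:tube}, each path $P_\sigma f\circ\gamma|_{[0,\ell]}$ has length at least $\ell_0$. Since $\bar\phi$ is even, we get
\begin{equation}\label{eq:periods}
\int_0^\ell I(s,\tau)\,ds\ge\frac{\tau\ell_0^2}\ell,\qquad \int_0^\ell\Phi(s,\tau)\,ds=0 .
\end{equation}

Fix $s_0\in\mathbb R$ and a small $t>0$. By the definition of $\ell$, there is a $1$-Lipschitz function $u$ with $u(\gamma(s_0+\ell))-u(\gamma(s_0))>\ell-t^2$. By Corollary \ref{cor:heat}(2), $J_\Lambda^2u\to u$ in $C(Z)$, and the Lipschitz constants tend to at most $1$. So we may assume that $u\in\cD^2$ and $|\nabla u|^2\lesssim1$. Put
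\[
\tau(s)=t\sin^2\frac{\pi(s-s_0)}\ell,\qquad c(s)=\frac{\tau'(s)}{\tau(s)} .
\]
Then $c^2\tau=4t(\pi/\ell)^2\cos^2(\pi(s-s_0)/\ell)=O(t)$.

The functions $P_\sigma u$, $P_\sigma f$ and $P_\sigma\bar\phi$ depend continuously on $\sigma>0$ in the Lipschitz norm. So for almost every $s$ they are all differentiable along $\gamma$ at $s$. By Lemma \ref{lem:geo}(2), Proposition \ref{prop:key} then bounds the derivative of $p(\tau)\circ\gamma$ at $s$, for every choice of the parameters. Take $\tau=\tau(s)$ and $c=c(s)$, and let $a(\sigma)$ tend to $2\alpha(P_{\tau-\sigma}f\circ\gamma)'(s)$ in $L^2$. Since $c\tau=\tau'$, we obtain
\[
\frac d{ds}\Big(P_{\tau(s)}u(\gamma(s))\Big)\le1-(\alpha-8\alpha^2\delta)I(s,\tau)-c\,\Phi(s,\tau)+\frac{\alpha+5\delta}4c^2\tau+\frac{\kappa\tau}2+O(t^{3/2}).
\]

Integrate over $[s_0,s_0+\ell]$. Since $\tau$ vanishes at both ends, the left side gives at least $\ell-t^2$. The resulting inequality does not involve $u$, and we average it over $s_0\in[0,\ell]$. The means of $\tau$ and $c^2\tau$ are $t/2$ and $2t\pi^2/\ell^2$. So \eqref{eq:periods} gives
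\[
0\le-\frac{c_*t}{2\ell}+\frac{\kappa\ell t}4+O(t^{3/2}).
\]
Divide by $t$ and let $t\to0$.
\end{proof}

\section{Proof of the main theorems}

\subsection{Comparison}
\begin{proof}[Proof of Theorem \ref{thm:comp}]
Let $\rho$ be large, in terms of $n$, $B$ and $\lambda$. By Proposition \ref{prop:long}, we can choose $\kappa\le1/\rho$ so small that $\ell>2\rho$. At every point of $Z$, some odd $1$-Lipschitz function is then larger than $\rho$. By compactness, there are odd $1$-Lipschitz functions $u_1,\dots,u_N$ with $\max_i|u_i|>\rho$.

Partition $M$ into sets $A_i$ on which $|u_i|$ is the largest of these functions. Put
\[
s_i=(1-\rho^{-1})1_{A_i}+(N\rho)^{-1},\qquad v_i=\max(-1,\min(1,u_i/\rho)).
\]
Apply Corollary \ref{cor:heat}(1) to $h=\sum\xi_is_i$, and note that $h^2\le\sum\xi_i^2s_i$. Letting $\xi$ run through a fine net in the unit sphere, we find that the matrix $(\nabla P_ts_i/\sqrt{P_ts_i})$ has squared operator norm $\lesssim2/t$. Its rank is at most $n$. Hence, whatever the value of $N$,
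\begin{equation}\label{eq:fisher}
\sum_i\frac{|\nabla P_ts_i|^2}{P_ts_i}\lesssim\frac{2n}t\qquad\text{for }0<t\le\rho .
\end{equation}

Define an odd map $G$ by $G_i=v_i\sqrt{P_\rho s_i}$. Then $|G|\le1$ and $|dG|^2\lesssim n/\rho+2/\rho^2$. The quantity $\lim\sum_i\int(1-v_i^2)P_ts_i$ is at most $1/\rho$ at $t=0$. By \eqref{eq:fisher} and integration by parts, its derivative is at most $2\rho^{-1}\sqrt{2n/t}$. At $t=\rho$ it equals $\lim\int(1-|G|^2)$. Therefore
\begin{equation}\label{eq:G}
\lim\int\big(1-|G|^2+|dG|^2\big)\le C_n\rho^{-1/2}.
\end{equation}
Replacing $G$ by $J_\Lambda G$ for large $\Lambda$, we may also assume that the components of $G$ lie in $\cD$.

For small $\varepsilon>0$, consider the odd map $F'=(\sqrt{1-\varepsilon|G|^2}\,F,\sqrt\varepsilon\,G)$ to a unit sphere. It satisfies $e_{F'}\le(1-\varepsilon|G|^2)e_F+2\varepsilon|dG|^2$. Since $\lambda\le\partial_{e_F}\cP\le B$,
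\[
\cP(F')\le\cP(F)-\varepsilon H,\qquad H=\lambda|G|^2\Upsilon(e_F)-2B|dG|^2 .
\]
Near maximality gives \eqref{eq:small}, with $\varepsilon$ in place of $\delta$. As $|H|$ is form bounded, the proof of Lemma \ref{lem:crit} shows that $\lim\int H\le0$. By \eqref{eq:energy} and \eqref{eq:G}, this implies $\lambda^2/B\le2BC_n\rho^{-1/2}$. That is false for large $\rho$.
\end{proof}

\subsection{Rigidity}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $R_g>0$ and put $g_0=R_g\,g/(n(n-1))$. The operator in Theorem \ref{thm:comp} is then $-4\Delta_g$. If $\sys_w(g_0)>\pi$, a slightly smaller multiple of $g_0$ contradicts Theorem \ref{thm:comp}. This proves the scaling invariant inequality.

Suppose that $\sys_w(g_0)=\pi$. With $g_0$ fixed, $g$ maximizes the eigenvalue in Theorem \ref{thm:comp}, and its eigenfunction is constant. The first variation in a direction $k$ is a non-zero multiple of $\int\ip{\Ric_g-(n-1)g_0}k\,dv_g$. So $\Ric_g=(n-1)g_0$, and $g$ is Einstein by Schur's lemma.

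Rescale so that $g=g_0$. Then $\tM$ has $\Ric=(n-1)g$ and diameter at least $\pi$. By Cheng's maximal diameter theorem \cite{Ch}, it is the unit sphere. The only free isometric involution of the sphere is the antipodal map, so $M$ is the round $\mathbb{RP}^n$.

If $R_g\ge n(n-1)$, then $g\le g_0$, and the first statement follows from the second.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:minoo}]
If $\II(v,v)>0$ somewhere on $\partial X$, a short boundary geodesic tangent to $v$ can be shortened by pushing it inward. Hence $\II\le0$, and $H\ge0$ forces $\II=0$. Identifying antipodal boundary points therefore gives a closed manifold $M$ with a $C^{1,1}$ metric $g$.

Extend the identity of $\mathbb S^{n-1}$ to a map from $X$ to the ball, by coning on a collar and collapsing the rest. It induces a map $M\to\mathbb{RP}^n$ of odd degree. The pulled back class $w$ is dual to the image of $\partial X$, and $w^n\ne0$.

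A generic loop with $w\ne0$ consists of an odd number of arcs in $X$, each starting at the antipode of the end of the previous one. Replace each arc by a minimizing geodesic of $\mathbb S^{n-1}$, which is no longer. Applying the antipodal map to every second arc gives a path between antipodal points of $\mathbb S^{n-1}$. So $\sys_w(g)\ge\pi$.

Theorem \ref{thm:comp} extends to $C^{1,1}$ metrics by mollification, since the scalar curvatures converge in every $L^p$ with $p<\infty$. Take $g_0=g$. Then the eigenvalue is zero, $R_g=n(n-1)$, and the eigenfunction is constant. Variations supported in the interior of $X$ give $\Ric_g=(n-1)g$, as above. Hang and Wang \cite{HW} proved that a compact manifold with $\Ric\ge(n-1)g$, whose boundary is convex and isometric to $\mathbb S^{n-1}$, is the hemisphere.
\end{proof}

\appendix
\section{One-sided weighted slicing}

We prove Proposition \ref{prop:slice} by induction on the dimension. The slices may be singular. We keep later slices away from the singular set by means of prescribed mean curvatures that become infinite. This follows the shielding idea of Lesourd--Unger--Yau \cite{LUY}, and the use of superharmonic functions in \cite{BHHSZ,BW,BZ}. In this appendix all integrals are Riemannian, and are taken on the base of the double cover.

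A \emph{datum} consists of a Riemannian $k$-manifold $X$ without boundary, possibly incomplete, a double cover of $X$, and an odd map $F$ to a unit sphere. It also includes, for $1\le i\le k$, a smooth odd function $z_i$, a continuous odd function $h_i$ with values in $[-\infty,\infty]$, and a continuous even function $b_i$. We require the following.
\begin{enumerate}
\item[(a)] Where $h_i$ is finite, it is locally Lipschitz and $2|\nabla h_i|-h_i^2\le b_i$.
\item[(b)] Where $h_i>0$, we have $z_i\ge2$.
\item[(c)] The sets $K_i=\overline{\{|h_i|<\infty\}}$ have compact intersection.
\end{enumerate}
Thus $\max_i|z_i|\ge2$ outside a compact set. Add to each $z_i$ a generic odd function of absolute value less than $1$. The parity of the number of common zeros in $X$ does not depend on this choice. We call the datum \emph{essential} if this number is odd.

A continuous function $V$ is \emph{admissible} if $\int(4|\nabla\psi|^2+(R-V)\psi^2)\ge0$ for all $\psi\in C_c^\infty(X)$. Fix $t>0$ and put
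\[
p_i=|dF|+|\nabla z_i|-1+t(b_i+2|dF|^2).
\]

\begin{prop}\label{prop:A}
If the datum is essential and $V$ is admissible, then the function $\varrho=\exp(-tV+\sum_ip_i)$ satisfies $\int_X\varrho\ge1$.
\end{prop}

Proposition \ref{prop:slice} follows by taking $X=M$, $z_i=h_i=b_i=0$ and $V=R^\phi$. The number of common zeros is then $w^n[M]$ modulo $2$.

\begin{proof}
If $k=0$, then $X$ is a non-empty finite set and $V\le0$. Let $k\ge1$ and $\eta>0$. Choose compact smooth domains $D,D'$ with $\bigcap_iK_i\subset\operatorname{int}D$ and $D\subset\operatorname{int}D'$. Put $K'=\bigcap_{i\ge2}K_i$.

\emph{Step 1: the weight.} Let $U_0=t^{-1}\sum_{i\ge2}p_i+b_1+2|dF|^2$, and choose a smooth $U$ with $U_0-\eta\le U\le U_0$ on $D'$. Minimize
\[
\int\big(4|\nabla\psi|^2+(R-U)\psi^2+t^{-1}\psi^2(\log\psi^2-1)\big)
\]
over $H^1_0(D')$. Small multiples of a fixed function have negative energy, so the minimizer is non-zero on each component. By the maximum principle and elliptic regularity, we may take it to be smooth and positive in the interior.

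Write $\psi^2=e^{-\phi}$. The Euler--Lagrange equation is $R^\phi=U+\phi/t$. Multiplying it by $\psi^2$ and using the admissibility of $V$, we get
\[
\int(|dF|+|\nabla z_1|-1)\psi^2\le\int\psi^2\log(\varrho/\psi^2)\le\int_{D'}(\varrho-\psi^2).
\]
Hence $\int(|dF|+|\nabla z_1|)\psi^2\le\int_X\varrho$.

\emph{Step 2: a competitor.} Let $\xi$ be a standard Gaussian vector and put $u=\operatorname{erf}(\xi\cdot F/\sqrt2)+z_1$. At each point the first summand is uniformly distributed on $(-1,1)$, and $\xi\cdot dF$ is independent of $\xi\cdot F$. By the Kac--Rice formula, the expectation of $\int_{\{u=0\}}\psi^2$ is at most $\frac12\int(|dF|+|\nabla z_1|)\psi^2$. Fix $\xi$ such that $0$ is a regular value of $u$ and $\int_{\{u=0\}}\psi^2\le\int_X\varrho$. Put $\Omega_0=\{u<0\}$.

\emph{Step 3: the slice.} Truncate $h_1$ at $\pm\Lambda$, with $\Lambda$ large, and mollify. This gives a smooth odd $h$ with $hu\ge0$ and $2|\nabla h|-h^2\le b_1+\eta$ on $D$. Minimize
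\[
\int_{\partial^*\Omega\cap D}\psi^2+\int_{\Omega\triangle\Omega_0}|h|\psi^2
\]
among sets $\Omega$ of locally finite perimeter in the double cover that agree with $\Omega_0$ outside $D$, and that the deck transformation maps to their complement. A minimizer exists, and the minimum is at most $\int_X\varrho$.

By (c), $h_1$ is infinite near the compact set $\partial D\cap K'$. So this set is covered by fixed balls on which $|h|=\Lambda$ and $u\ne0$. In these balls $\Omega\triangle\Omega_0$ has volume $O(1/\Lambda)$. On the other hand, removing a small ball from $\Omega\triangle\Omega_0$ does not increase the bulk term. The isoperimetric inequality then gives a lower density bound for $\Omega\triangle\Omega_0$ that is independent of $\Lambda$. Hence $\Omega=\Omega_0$ near $\partial D\cap K'$ once $\Lambda$ is large.

By the regularity theory for perimeter minimizers \cite{Ma}, the image of $\partial\Omega$ in $\operatorname{int}D$ is the union of a smooth hypersurface $\Sigma$ of finite volume and a closed set of Hausdorff dimension at most $k-8$. Let $S_0$ be the part of this singular set that lies in $K'$. It is compact.

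On the double cover of $\Sigma$ we have $H_\phi=-h$, and the stability inequality holds for odd test functions. Apply it to the components of $\zeta F$, where $\zeta\in C_c^\infty(\Sigma)$, and sum. By \eqref{eq:gauss} and Step 1,
\begin{equation}\label{eq:stab}
\int_\Sigma\big(2|\nabla\zeta|^2+(R_\Sigma^\phi-V_1)\zeta^2\big)e^{-\phi}\ge0,\qquad V_1=\frac1t\Big(\phi+\sum_{i\ge2}p_i\Big)-2\eta .
\end{equation}

Let $c_2,\dots,c_k$ be generic small linear functions of $F$, and put $y_i=z_i-c_i$. Their common zero set is a curve in $K'$ that misses $S_0$ and is transverse to $\Sigma$ and to $\{u=0\}$. Along this curve, the indicator function of $\Omega\triangle\Omega_0$ has compact support and jumps at each crossing. The curve meets $\{u=0\}$ an odd number of times, since the datum is essential. So it meets $\Sigma$ an odd number of times.

If $S_0$ is empty, the functions with $i\ge2$ form an essential datum on $\Sigma$, and $V_1$ is admissible by \eqref{eq:gs}. The induction hypothesis gives
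\begin{equation}\label{eq:ind}
1\le e^{2t\eta}\int_\Sigma\psi^2\le e^{2t\eta}\int_X\varrho .
\end{equation}

\emph{Step 4: the singular set.} Now let $S_0\ne\emptyset$, and put $d=k-1\ge7$. For each $l\ge1$, cover $S_0$ by finitely many balls $B(x,r)$ centred on $S_0$, with $r\le2^{-l}$ and $\sum r^{d-6}\le2^{-l}$. Let $\Gamma_x$ be the function $\dist(x,\cdot)^{3-d}$, cut off at a fixed small radius. Since $\Sigma$ has bounded mean curvature, $L_\Sigma\Gamma_x\le C$.

Let $G=\sum r^{d-6}\Gamma_x$, where the sum runs over the balls of all the covers. Then $G$ is smooth away from $S_0$, and $L_\Sigma G\le C$. On each doubled ball $B(x,2r)$ of a fine cover, $G\ge r^{-3}/C$.

Put $y=\log(1+\tau G)$, where $\tau>0$ is small. Below, $C$ is independent of $\tau$. Integration by parts gives
\[
\int_\Sigma2|\nabla\zeta|^2e^{-\phi}\ge\int_\Sigma\big(-L_\Sigma y-\tfrac12|\nabla y|^2\big)\zeta^2e^{-\phi}.
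\]
Adding this to \eqref{eq:stab} shows that $\tilde V=V_1+\frac12|\nabla y|^2-C\tau$ is admissible on $\Sigma$.

Let $\vartheta(s)=(1-s)^{-2}-1$ on $[0,1)$, with $\vartheta=0$ for $s\le0$ and $\vartheta=\infty$ for $s\ge1$. For every $\varepsilon>0$ we have $\vartheta'\le\varepsilon\vartheta^2+C_\varepsilon$. Given $a\ge2$, put
\[
\sigma'=(e^{(y-a)/2}-1)_+,\qquad \sigma''=\max\ r^{-1}\vartheta\big(2-\dist(x,\cdot)/r\big),
\]
where the maximum runs over the balls of the $l$-th cover. Then
\[
2|\nabla\sigma'|\le\tfrac78\sigma'^2+6+\tfrac13|\nabla y|^2,\qquad 2|\nabla\sigma''|\le\sigma''^2+Cr^{-2}.
\]
For large $l$, the lower bound on $G$ gives $Cr^{-2}\le\sigma'^2/8$ on $B(x,2r)$. So $\sigma=\sigma'+\sigma''$ vanishes where $y\le a$, is infinite near $S_0$, and satisfies $2|\nabla\sigma|-\sigma^2\le6+\frac13|\nabla y|^2$.

The function $y$ is bounded on $\{\sigma<\infty\}$. By increasing $a$ successively, we obtain such functions $\sigma_2,\dots,\sigma_k$ for which the sets $\{0<\sigma_i<\infty\}$ lie in disjoint compact ranges of $y$.

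Choose $\delta>0$ with $\max_i|y_i|>2\delta$ on $S_0$. Let $\chi$ be smooth and non-decreasing, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For $i\ge2$, define on $\Sigma$
\[
\tilde z_i=z_i+\frac3\delta\chi(y)y_i,\qquad \tilde h_i=h_i+\operatorname{sgn}(y_i)\min\big\{\sigma_i,\vartheta(|y_i|/\delta-1)\big\}.
\]
The two summands of $\tilde h_i$ never have opposite signs. So (a) holds with continuous functions $\tilde b_i$ such that
\[
\sum_i(\tilde b_i-b_i)\le\big(\tfrac13|\nabla y|^2+C\big)1_{\{y\ge1\}}.
\]
Condition (b) holds by construction. Condition (c) holds because some $\tilde h_i$ is infinite near each point of $S_0$. The new datum is essential, since $\tilde z_i-c_i$ is a positive multiple of $y_i$.

Finally, $|\nabla\tilde z_i|\le|\nabla z_i|+C(1+|\nabla y|)1_{\{y\ge1\}}$. The gain $\frac12|\nabla y|^2$ in $\tilde V$ absorbs all the terms that contain $\nabla y$. So the induction hypothesis gives
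\[
1\le e^{2t\eta+C\tau}\int_\Sigma\psi^2+C\,\mathrm{Vol}\big(\Sigma\cap\{y\ge1\}\big).
\]
Letting $\tau\to0$ proves \eqref{eq:ind} in this case too. Now let $\eta\to0$.
\end{proof}

\end{document}
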